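\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage{algorithm,algorithmic}

\newcommand{\Gs}{\mathcal{G}}
\newcommand{\Vs}{\mathcal{V}}
\newcommand{\Es}{\mathcal{E}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ft}{\tilde{f}}
\newcommand{\fh}{\hat{f}}
\newcommand{\osc}{\operatorname{osc}}

\newtheorem{prob}{Problem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}
\title{Planar Networks with Interacting Edge Capacities -- Line Embeddings, Flows, and Cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how well a random $1$-Lipschitz map into the real line can preserve the distances among $k$ vertices of a planar graph. We show that the optimal distortion is $\Theta(\sqrt{\log k})$, and that the same holds for graphs that exclude any fixed minor. The upper bound was known for series-parallel graphs, while for planar graphs it improves on $O(\log k)$. As a consequence, we obtain a multicommodity flow-cut gap of $O(\sqrt{\log k})$ for minor-free networks with node capacities and, more generally, with submodular capacities on the edges at each node.
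\end{abstract}

\section{Introduction}

Multicommodity flows and sparse cuts are basic tools in routing, graph partitioning and the design of divide-and-conquer algorithms. In the classical model, every edge has a capacity of its own. In many networks, however, edges compete for a resource, such as the throughput of the node at which they meet. Shared resources are described by \emph{submodular} functions $f:2^{\Es}\to\R_+$ on sets of edges, that is, functions with
\[
f(A)+f(B)\ \ge\ f(A\cup B)+f(A\cap B)\qquad\text{for all } A,B\subseteq\Es .
\]

\citet{jb} study $(s,t)$-cuts with such costs under the name of \emph{cooperative cuts}. Their analysis rests on localizing the interaction. Each cut edge is charged to one endpoint, and when a cut is obtained by thresholding a potential on the nodes, the charge at each node is a Lov\'asz extension. For a single pair $s,t$, the distance from $s$ is a suitable potential. For many pairs, one potential has to separate most of them at once. Because edges interact, it must moreover be flat on all edges of a group \emph{simultaneously}; being flat on each edge on average is not enough. In this paper, we determine how good such potentials can be in planar and minor-free graphs.

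\subsection{Line embeddings and polymatroidal cuts}

Let $\Gs=(\Vs,\Es)$ be a connected undirected graph. Nonnegative edge lengths induce a shortest path distance $d$. A \emph{potential} $F:\Vs\to\R$ is \emph{$K$-Lipschitz} if $|F(u)-F(v)|\le K\,d(u,v)$ for all $u,v$.

\begin{prob}[Dominated line embedding]\label{prob:line}
Given $\Gs$, edge lengths, and a set $T\subseteq\Vs$ of $k$ terminals, find a random potential $F$ that is always $1$-Lipschitz and satisfies
\[
\E\,|F(x)-F(y)|\ \ge\ d(x,y)/D\qquad\text{for all } x,y\in T,
\]
with the \emph{distortion} $D$ as small as possible.
\end{prob}

The optimal $D$ is also known as the dominated $\ell_1$ distortion \citep{mr01}. It bounds the distortion of embedding $T$ into both $\ell_1$ and $\ell_2$.

In a \emph{polymatroidal network}, each node $v$ has a nondecreasing submodular function $f_v$ on the set $\delta(v)$ of its incident edges. The cost of an edge set $C$ is
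\begin{equation}\label{eq:conv}
\fh(C)=\min\sum_{v\in\Vs}f_v(C_v),
\end{equation}
where the minimum is over all partitions of $C$ into sets $C_v\subseteq\delta(v)$. This is the local cost that \citet{jb} use as a surrogate for a cooperative cut. It goes back to the polymatroidal flows of \citet{lm82} and \citet{h82}.

\begin{prob}[Polymatroidal sparsest cut]\label{prob:cut}
Given a polymatroidal network and pairs $s_i\ne t_i$ with demands $b_i>0$, find $S\subseteq\Vs$ of minimum \emph{sparsity} $\fh(\delta(S))/b(S)$. Here $\delta(S)$ is the set of edges leaving $S$, and $b(S)>0$ is the total demand of the pairs with exactly one end in $S$.
\end{prob}

The \emph{flow-cut gap} is the ratio between the minimum sparsity and the maximum concurrent flow, which we define in Section~\ref{sec:relax}. The parameter $k$ is then the number of distinct nodes among the $s_i,t_i$.

\subsection{Relation to the literature}

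For ordinary edge capacities, the flow-cut gap is governed by embeddings into $\ell_1$ and is $O(\log k)$ \citep{llr95,ar98}. \citet{rao99} embedded planar metrics into $\ell_2$, and hence into $\ell_1$, with distortion $O(\sqrt{\log k})$; see also \citep{klmn05}. \citet{gnrs04} conjectured that a constant is possible in $\ell_1$ for every proper minor-closed family.

Embeddings into $\ell_1$ or $\ell_2$ do not suffice once edges interact. \citet{fhl08} showed that line embeddings can take their place for node capacities, and \citet{ckrv15} extended this to polymatroidal networks. Both obtain a gap of $O(\log k)$ from the embedding of \citet{b85}.

Better bounds have required restrictions on the graph or on the demands (Table~\ref{tab:known}). The closest result is due to \citet{bkl07}, who solve Problem~\ref{prob:line} with distortion $O(\sqrt{\log k})$ on series-parallel graphs. This matches a lower bound of \citet{nr03}. To the best of our knowledge, no bound better than $O(\log k)$ was known for planar graphs, either for Problem~\ref{prob:line} or for the node-capacitated flow-cut gap with arbitrary demands.

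\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|p{0.40\textwidth}|c|p{0.30\textwidth}|}
\hline
Instances & Gap & Reference\\ \hline
all graphs & $O(\log k)$ & \citet{fhl08}\\
minor-free, product demands & $O(1)$ & \citet{rab08,fhl08}\\
series-parallel & $O(\sqrt{\log k})$ & \citet{bkl07}\\
planar, terminals on one face & $O(1)$ & \citet{lmm15}\\
planar, terminals on $\gamma\ge2$ faces & $O(\log\gamma)$ & \citet{klr19}\\
minor-free, arbitrary demands & $O(\sqrt{\log k})$ & Corollary~\ref{cor:node}\\ \hline
\end{tabular}
\caption{Upper bounds on the flow-cut gap with node capacities.}
\label{tab:known}
\end{table}

Our proof combines several known tools. The starting functions, one for each distance scale, are those of \citet{rao99}. We smooth them with a soft minimum, as is common in optimization \citep{nes05}. Balls in minor-free graphs have bounded VC-dimension \citep{cev07,bt15}, and we use a variant of this fact in the spirit of \citep{lw24}. Restricting a function to the points where its slope is small and then extending it is the Lipschitz truncation of analysis \citep{af84}. The new step is Lemma~\ref{lem:slope}: after smoothing, the \emph{largest} slope of a random signed sum at a given point is of the same order as a typical slope.

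\subsection{Summary of main contributions}

Our results hold for graphs without a $K_h$ minor, for any fixed $h$. Planar graphs have $h=5$.
\begin{itemize}
\item We solve Problem~\ref{prob:line} with distortion $O(\sqrt{\log k})$ (Theorem~\ref{thm:line}). This is optimal up to a constant factor, already for planar graphs.
\item We show that the flow-cut gap of polymatroidal and node-capacitated networks is $O(\sqrt{\log k})$ (Theorem~\ref{thm:gap} and Corollary~\ref{cor:node}). We do not claim that this bound is tight.
\item For arbitrary submodular capacities, local or not, we show that the worst-case gap between flows and potentials is $\Theta(\sqrt{\log k})$ (Corollary~\ref{cor:coop}).
\end{itemize}
Section~\ref{sec:motiv} describes the special cases of interest, and Section~\ref{sec:lower} recalls the lower bound. Section~\ref{sec:relax} reduces cuts to potentials. The potentials are constructed in Section~\ref{sec:algo} and applied in Section~\ref{sec:cons}.

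\subsection{Notation and technical preliminaries}

All capacity functions are nondecreasing, submodular and zero on the empty set. The \emph{Lov\'asz extension} of such a function is
\[
\ft(y)=\int_0^\infty f(\{e: y(e)\ge t\})\,dt,\qquad y\ge0 .
\]
It is nondecreasing, convex and positively homogeneous, and $\ft(\chi_A)=f(A)$ for the indicator vector $\chi_A$ of a set $A$ \citep{lo83}.

For $g:T\to\R$, we write $\osc g=\max g-\min g$. A $1$-Lipschitz function $F$ on $T$ extends to a $1$-Lipschitz function on $\Vs$ via $F(v)=\min_{x\in T}(F(x)+d(v,x))$. \emph{Random signs} are independent and uniform in $\{-1,1\}$. Unless written as $\ln$, logarithms are binary.

We use two published results. The first is the existence of padded decompositions.

\begin{lemma}[\citealp{kpr93,ft03}]\label{lem:pad}
For every $h$ there is a number $\alpha=\alpha_h\ge1$, with $\alpha_h=O(h^2)$, for which the following holds. For every $K_h$-minor-free graph with edge lengths and every $\Delta>0$, one can sample in polynomial time a partition of the nodes into clusters such that
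\begin{enumerate}
\item any two nodes in the same cluster have distance at most $\Delta$, and
\item for each node $v$, with probability at least $1/2$, the cluster of $v$ contains all nodes within distance $\Delta/\alpha$ of $v$.
\end{enumerate}
\end{lemma}

Later work gives $\alpha_h=O(h)$ \citep{aggnt19} and $\alpha_h=O(\log h)$ \citep{cf25}. Any of these bounds may be used below.

A set $J$ is \emph{shattered} by a family $\Ss$ if every subset of $J$ equals $S\cap J$ for some $S\in\Ss$. The \emph{VC-dimension} of $\Ss$ is the largest size of a shattered set. The second result is the chaining bound for such families.

\begin{lemma}[\citealp{dud78}; see also \citealp{dl01}]\label{lem:dudley}
There is an absolute constant $C_0$ such that, for every nonempty family $\Ss$ of subsets of an $L$-element set with VC-dimension at most $h$, where $h\ge1$, and random signs $\varepsilon_j$,
\[
\E\max_{S\in\Ss}\Big|\sum_{j\in S}\varepsilon_j\Big|\ \le\ C_0\sqrt{hL}.
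\]
\end{lemma}

\section{Motivation and special cases}\label{sec:motiv}

\paragraph{Edge capacities.} If $f_v(A)=\sum_{e\in A}\mathrm{cap}(e)$ at every node, then \eqref{eq:conv} is the usual weight of a cut. The relaxed cost is linear in the edge lengths. It is therefore enough to bound the expected stretch of each edge separately.

\paragraph{Node capacities.} If $f_v(A)=\mathrm{cap}(v)$ for all nonempty $A\subseteq\delta(v)$, then paying for $v$ once removes all of its edges. The Lov\'asz extension is $\mathrm{cap}(v)$ times the largest length of an edge at $v$. We must now control an expected maximum, and the degree of $v$ can be arbitrarily large even in a planar graph. General functions $f_v$ interpolate between these two cases. They model, for example, interference in wireless networks \citep{ckrv15}.

\paragraph{Fully cooperative capacities.} \citet{jb} also consider one function $f$ on all of $\Es$. An extreme example is $f(A)=\min\{1,|A|\}$, with $\ft(y)=\max_e y(e)$. The relaxed cost of a potential is then its Lipschitz constant with respect to unit edge lengths. In this sense, Problem~\ref{prob:line} is the case of maximal interaction, and solving it handles all other cases.

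\section{Lower bounds}\label{sec:lower}

We recall the argument of \citet{nr03}, in the weighted form needed for Corollary~\ref{cor:coop}. Let $\Gs_0$ be an edge $st$ of length one. To obtain the \emph{diamond graph} $\Gs_i$, replace each edge $uv$ of $\Gs_{i-1}$ by two paths $u\,a\,v$ and $u\,a'\,v$ whose edges have length $2^{-i}$. We call $\{a,a'\}$ a \emph{diagonal}. For $q\ge1$, the graph $\Gs_q$ is planar and has at most $4^q$ nodes. Let $Q$ consist of $\{s,t\}$ and all diagonals.

\begin{proposition}\label{prop:lower}
In $\Gs_q$, we have $\sum_{\{x,y\}\in Q}d(x,y)^2=q+1$, while every $1$-Lipschitz potential satisfies
\[
\sum_{\{x,y\}\in Q}d(x,y)\,|F(x)-F(y)|\ \le\ \sqrt{q+1}.
\]
Hence, Problem~\ref{prob:line} requires $D=\Omega(\sqrt{\log k})$ on planar graphs.
\end{proposition}

\begin{proof}
Step $i$ creates $4^{i-1}$ diagonals, each at distance $2^{-(i-1)}$, and later steps preserve these distances. This gives the first claim.

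In each new $4$-cycle, the sum of the squared differences of $F$ along the four sides exceeds $(F(u)-F(v))^2+(F(a)-F(a'))^2$ by $(F(u)+F(v)-F(a)-F(a'))^2\ge0$. By induction on $q$,
\[
\sum_{\{x,y\}\in Q}(F(x)-F(y))^2\ \le\sum_{uv\in\Es(\Gs_q)}(F(u)-F(v))^2\ \le\ 1 .
\]
The Cauchy--Schwarz inequality gives the second claim. Taking expectations yields $(q+1)/D\le\sqrt{q+1}$.
\end{proof}

\section{Relaxation and the flow dual}\label{sec:relax}

The two lemmas of this section are due to \citet{ckrv15} for polymatroidal networks. They are the multicommodity counterparts of the flow dual and the distance rounding in \citep{jb}. We include their short proofs.

Suppose that we have groups of edges $\Es_\gamma\subseteq\Es$ that cover $\Es$, with a capacity function $f_\gamma$ on the subsets of each group. A polymatroidal network has the groups $\delta(v)$, and a fully cooperative network has the single group $\Es$. Let $\mathcal{P}_i$ be the set of simple $(s_i,t_i)$-paths. The \emph{maximum concurrent flow} is
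\begin{align}
\nu^*=\max_{\nu,\varphi\ge0}\ \nu\quad\text{s.t.}\quad
&\sum_{P\in\mathcal{P}_i}\varphi_P\ge\nu b_i &&\text{for all } i,\label{eq:flow}\\
&\sum_{e\in A}\varphi(e)\le f_\gamma(A)&&\text{for all }\gamma\text{ and }A\subseteq\Es_\gamma,\nonumber
\end{align}
where $\varphi(e)$ is the total flow on the paths that use $e$.

\begin{lemma}\label{lem:dual}
There are vectors $y_\gamma\in\R_+^{\Es_\gamma}$ such that $\sum_\gamma\ft_\gamma(y_\gamma)\le\nu^*$ and $\sum_i b_i\,d(s_i,t_i)\ge1$, where $d$ is the distance for the edge lengths $\ell(e)=\sum_{\gamma:\,e\in\Es_\gamma}y_\gamma(e)$.
\end{lemma}

\begin{proof}
The linear program \eqref{eq:flow} is feasible and bounded. By duality, there are $\mu_i,\lambda_{\gamma,A}\ge0$ with $\sum_{\gamma,A}\lambda_{\gamma,A}f_\gamma(A)=\nu^*$ and $\sum_ib_i\mu_i\ge1$, such that $\sum_{\gamma,A}\lambda_{\gamma,A}|P\cap A|\ge\mu_i$ for all $P\in\mathcal{P}_i$. Set $y_\gamma=\sum_A\lambda_{\gamma,A}\chi_A$. Then $d(s_i,t_i)\ge\mu_i$. Convexity and homogeneity give $\ft_\gamma(y_\gamma)\le\sum_A\lambda_{\gamma,A}f_\gamma(A)$.
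\end{proof}

\begin{lemma}\label{lem:round}
Consider a polymatroidal network with edge lengths $\ell(uv)=y_u(uv)+y_v(uv)$, where $y_v\in\R_+^{\delta(v)}$. Let $F$ be $1$-Lipschitz with $\sum_ib_i|F(s_i)-F(t_i)|>0$. Then one of the sets $S_\theta=\{v:F(v)\le\theta\}$ has sparsity at most
\[
\frac{2\sum_v\ft_v(y_v)}{\sum_ib_i|F(s_i)-F(t_i)|}.
\]
\end{lemma}

\begin{proof}
If $e=uv\in\delta(S_\theta)$, then $|\theta-F(u)|+|\theta-F(v)|\le y_u(e)+y_v(e)$. So $e$ has an endpoint $w$ with $y_w(e)\ge|\theta-F(w)|$, and we charge $e$ to $w$. By monotonicity,
\begin{align*}
\int_\R\fh(\delta(S_\theta))\,d\theta
&\le\sum_v\int_\R f_v\big(\{e\in\delta(v):y_v(e)\ge|\theta-F(v)|\}\big)\,d\theta\\
&=2\sum_v\ft_v(y_v).
\end{align*}
On the other hand, $\int_\R b(S_\theta)\,d\theta=\sum_ib_i|F(s_i)-F(t_i)|$. Some $\theta$ with $b(S_\theta)>0$ attains at most the ratio of the two integrals.
\end{proof}

\section{Approximation by smooth potentials}\label{sec:algo}

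Throughout this section, $\Gs$ has no $K_h$ minor, $k\ge2$, and $\alpha$ is as in Lemma~\ref{lem:pad}. We contract all edges of length zero, so that distinct terminals have positive distance. If only one terminal remains, there is nothing to prove. We set
\[
\beta=2\alpha\ln k\ \ge\ 1 .
\]

The plan is to add $L=O(\log k)$ functions, one for each distance scale, with random signs. Between two fixed points, the sum typically has slope $O(\sqrt L)$. Its largest slope can nevertheless be of order $L$. For example, at the center of a star with $2^L$ legs, every sign pattern may be aligned with the slopes of the $L$ functions on some leg. We remove this obstacle by replacing each function with a smooth surrogate.

\subsection{Smoothing a single scale}

Near each terminal, the surrogate behaves like an average of distance functions.

\begin{lemma}\label{lem:single}
For every $\Delta>0$, there is a random function $g:T\to\R$ with the following properties.
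\begin{enumerate}
\item[(a)] Always, $\osc g\le2\Delta$.
\item[(b)] If $x,y\in T$ and $d(x,y)>\Delta$, then $|g(x)-g(y)|\ge\Delta/(2\alpha)$ with probability at least $1/4$.
\item[(c)] Always, each $x\in T$ has a probability distribution $p_x$ on $T$ such that for all $z\in T$, with $\rho=d(x,z)$,
\[
\Big|g(z)-g(x)-\E_{c\sim p_x}\big[d(z,c)-d(x,c)\big]\Big|\ \le\ \rho\,\min\Big\{2,\frac{\beta\rho}{2\Delta}\Big\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Sample a partition as in Lemma~\ref{lem:pad}, and mark each cluster independently with probability $1/2$. Let $Z$ be the union of the marked clusters, and let $g^0(z)=\min\{\Delta,d(z,Z)\}$, where $d(z,\emptyset)=\infty$. With $\lambda=\beta/\Delta$, define
\begin{equation}\label{eq:soft}
g(z)=-\frac1\lambda\ln\sum_{c\in T}\exp\big(-\lambda\,(g^0(c)+d(z,c))\big).
\end{equation}
As $g^0$ is $1$-Lipschitz, $\min_{c\in T}(g^0(c)+d(z,c))=g^0(z)$ for $z\in T$. The sum has at most $k$ terms and $(\ln k)/\lambda=\Delta/(2\alpha)$. Therefore,
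\begin{equation}\label{eq:close}
g^0(z)-\frac{\Delta}{2\alpha}\ \le\ g(z)\ \le\ g^0(z).
\end{equation}
Since $0\le g^0\le\Delta$, this proves (a).

For (b), note that $x$ and $y$ lie in different clusters. With probability at least $1/8$, the cluster of $y$ is marked, while the cluster of $x$ is unmarked and contains all nodes within distance $\Delta/\alpha$ of $x$. In this case, $g^0(y)=0$ and $g^0(x)\ge\Delta/\alpha$, so \eqref{eq:close} gives $g(x)-g(y)\ge\Delta/(2\alpha)$. Exchanging $x$ and $y$ gives a second, disjoint event of probability at least $1/8$.

For (c), let $p_x(c)$ be proportional to $\exp(-\lambda(g^0(c)+d(x,c)))$. For $c\sim p_x$, the variable $U=d(z,c)-d(x,c)$ lies in $[-\rho,\rho]$, and \eqref{eq:soft} gives
\[
g(z)-g(x)=-\frac1\lambda\ln\E\,e^{-\lambda U}.
\]
Both this number and $\E U$ lie in $[-\rho,\rho]$, so they differ by at most $2\rho$. Moreover, Jensen's inequality and Hoeffding's lemma yield
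\[
-\lambda\,\E U\ \le\ \ln\E\,e^{-\lambda U}\ \le\ -\lambda\,\E U+\lambda^2\rho^2/2 .
\]
Hence, they also differ by at most $\lambda\rho^2/2$.
\end{proof}

\subsection{Bounding all slopes at a terminal}

Unlike arbitrary Lipschitz functions, distance functions in a minor-free graph form only few patterns. The next lemma makes this precise. Its proof is the Voronoi argument of \citep{cev07,bt15}.

\begin{lemma}\label{lem:vc}
Let $I$ be a finite set of integers. For $j\in I$, let $c_j\in\Vs$, $r_j\in\R$ and $u_j(z)=d(z,c_j)-r_j$. Then the family $\Ss$ of all sets
\[
\{j\in I:\ j\ge m,\ u_j(z)\le\theta\},\qquad z\in\Vs,\ \theta\in\R,\ m\in\mathbb{Z},
\]
has VC-dimension at most $h$.
\end{lemma}

\begin{proof}
Suppose that $\Ss$ shatters a set $J'$ of size $h+1$. Let $j_0=\min J'$ and $J=J'\setminus\{j_0\}$. A member of $\Ss$ that contains $j_0$ has $m\le j_0$. So for every $A\subseteq J$, there are $z_A\in\Vs$ and $\theta\in\R$ with
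\begin{equation}\label{eq:shatter}
u_i(z_A)\ \le\ \theta\ <\ u_l(z_A)\qquad\text{for all } i\in A,\ l\in J\setminus A .
\end{equation}

Partition $\Vs$ into cells $V_i$, $i\in J$, by assigning each node $v$ to the smallest index that minimizes $u_i(v)$. If $w$ lies on a shortest path from $v$ to $c_i$, then $u_i(w)=u_i(v)-d(v,w)$ and $u_l(w)\ge u_l(v)-d(v,w)$. Hence,
\begin{equation}\label{eq:mono}
u_l(w)-u_i(w)\ \ge\ u_l(v)-u_i(v)\qquad\text{for all } l\in J .
\end{equation}
In particular, if $v\in V_i$, then the whole path lies in $V_i$. By \eqref{eq:shatter}, $z_{\{i\}}\in V_i$. Thus every cell $V_i$ contains $c_i$ and induces a connected subgraph.

Now let $i\ne j$ in $J$, and consider shortest paths from $z_{\{i,j\}}$ to $c_i$ and to $c_j$. By \eqref{eq:shatter} and \eqref{eq:mono}, no node on these paths belongs to a cell $V_l$ with $l\notin\{i,j\}$. Together, they form a walk from $V_i$ to $V_j$ inside $V_i\cup V_j$. So some edge joins $V_i$ and $V_j$. Contracting the $h$ cells gives a $K_h$ minor, a contradiction.
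\end{proof}

We combine the last two lemmas into the main estimate.

\begin{lemma}\label{lem:slope}
Let $I$ be a set of $L$ consecutive integers. For $j\in I$, let $g_j$ be a fixed function that satisfies (a) and (c) of Lemma~\ref{lem:single} with $\Delta=2^j$. For random signs $\varepsilon_j$, define
\[
W=\sum_{j\in I}\varepsilon_jg_j,\qquad
\sigma(x)=\max_{z\in T\setminus\{x\}}\frac{|W(z)-W(x)|}{d(x,z)} .
\]
Then, for every $x\in T$,
\[
\E\,\sigma(x)\ \le\ K_0(L):=3C_0\sqrt{hL}+2\log\beta+7 .
\]
\end{lemma}

\begin{proof}
Fix $x$. For each $j\in I$, draw a terminal $c_j$ from the distribution $p_x$ of $g_j$, independently of the signs. These distributions do not depend on $z$. We write $\E_c$ for the expectation over all $c_j$. For $z\in T\setminus\{x\}$ and $\rho=d(x,z)$, let
\[
I_z=\{j\in I:2^j>\rho\},\qquad
a_j(z)=\frac{d(z,c_j)-d(x,c_j)}{\rho}\in[-1,1].
\]

By (a), the indices outside $I_z$ contribute at most $\sum_{2^j\le\rho}2\cdot2^j\le4\rho$ to $|W(z)-W(x)|$. For the indices in $I_z$, we apply (c). The $i$-th smallest of them, counting from $i=0$, satisfies $2^j>2^i\rho$. So the errors in (c) add up to at most
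\[
\rho\sum_{i\ge0}\min\{2,\beta2^{-i-1}\}\ \le\ \rho\,(2\lceil\log\beta\rceil+1)\ \le\ \rho\,(2\log\beta+3).
\]
Dividing by $\rho$ and moving $\E_c$ outside the maximum, we obtain
\begin{equation}\label{eq:linear}
\sigma(x)\ \le\ \E_c\max_{z\in T\setminus\{x\}}\Big|\sum_{j\in I_z}\varepsilon_ja_j(z)\Big|+2\log\beta+7 .
\end{equation}

Now fix the $c_j$, and let $\Ss$ be the family of Lemma~\ref{lem:vc} for $r_j=d(x,c_j)$. For every $z$ and $t$, the set $S_{z,t}=\{j\in I_z:a_j(z)\le t\}$ belongs to $\Ss$, with $\theta=t\,d(x,z)$. This includes $S_{z,1}=I_z$. Every $a\in[-1,1]$ satisfies $a=1-\int_{-1}^1\mathbf{1}[a\le t]\,dt$. Therefore,
\[
\Big|\sum_{j\in I_z}\varepsilon_ja_j(z)\Big|
=\Big|\sum_{j\in S_{z,1}}\varepsilon_j-\int_{-1}^1\sum_{j\in S_{z,t}}\varepsilon_j\,dt\Big|
\ \le\ 3\max_{S\in\Ss}\Big|\sum_{j\in S}\varepsilon_j\Big| .
\]
The right-hand side does not depend on $z$. By Lemmas~\ref{lem:dudley} and~\ref{lem:vc}, its expectation over the signs is at most $3C_0\sqrt{hL}$. This holds for every choice of the $c_j$, so the claim follows from \eqref{eq:linear}.
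\end{proof}

\subsection{Truncation on a band of scales}

From now on, let $L$ be the least positive integer with $2^L\ge128\,\alpha k\,K_0(L)$, and let $K=32K_0(L)$. Since $\alpha=O(h^2)$, we have
\begin{equation}\label{eq:param}
L=O(\log(hk)),\qquad K=O\big(\sqrt{h\log(hk)}\big),\qquad Kk\,2^{-L}\le\frac1{4\alpha}.
\end{equation}

Algorithm~\ref{alg:band} treats $L$ consecutive scales. It keeps the values of $W$ at the terminals with small slope and extends them to the other terminals. It also makes the result constant at much finer scales, so that different bands can later be added.

For the latter purpose, let $d_\tau$ be the shortest path distance in the complete graph on $T$ in which the pair $\{u,v\}$ has length zero if $d(u,v)\le\tau$, and length $d(u,v)$ otherwise. A simple path uses fewer than $k$ pairs, and hence
\begin{equation}\label{eq:dtau}
d(x,y)-k\tau\ \le\ d_\tau(x,y)\ \le\ d(x,y).
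\end{equation}

\begin{algorithm}[t]
\caption{Potential for the distances in $(2^a,2^{a+L}]$}\label{alg:band}
\begin{algorithmic}
\FOR{$j=a,\ldots,a+L-1$}
\STATE sample $g_j$ as in Lemma~\ref{lem:single} with $\Delta=2^j$, and a random sign $\varepsilon_j$
\ENDFOR
\STATE let $W=\sum_j\varepsilon_jg_j$ and $T'=\{x\in T:\sigma(x)\le K\}$
\STATE let $\tau=2^{a-L}$ and $M=\max_{x\in T}W(x)$
\STATE return $W_a(x)=\min\big\{M,\ \min_{z\in T'}\big(W(z)+K\,d_\tau(x,z)\big)\big\}$, with $\min\emptyset=\infty$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:band}
For every integer $a$, the function $W_a:T\to\R$ returned by Algorithm~\ref{alg:band} has the following properties.
\begin{enumerate}
\item[(i)] Always, $\osc W_a\le2^{a+L+1}$.
\item[(ii)] Always, $W_a$ is $K$-Lipschitz, and $W_a(x)=W_a(y)$ if $d(x,y)\le2^{a-L}$.
\item[(iii)] If $2^a<d(x,y)\le2^{a+L}$, then $|W_a(x)-W_a(y)|\ge d(x,y)/(8\alpha)$ with probability at least $1/16$.
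\end{enumerate}
\end{lemma}

\begin{proof}
All values of $W_a$ lie between $\min W$ and $\max W$, and $\osc W\le\sum_j2^{j+1}\le2^{a+L+1}$. This proves (i). The function $W_a$ is a minimum of functions that are $K$-Lipschitz for $d_\tau$, which proves (ii).

For (iii), choose $j\in\{a,\ldots,a+L-1\}$ with $2^j<d(x,y)\le2^{j+1}$. By Lemma~\ref{lem:single}(b), $|g_j(x)-g_j(y)|\ge2^j/(2\alpha)$ with probability at least $1/4$. Given all functions and all other signs, at least one of the two values of $\varepsilon_j$ makes $|W(x)-W(y)|\ge|g_j(x)-g_j(y)|$. Hence,
\[
\Pr\big[\,|W(x)-W(y)|\ge2^j/(2\alpha)\,\big]\ \ge\ 1/8 .
\]
By Lemma~\ref{lem:slope} and Markov's inequality, each terminal lies outside $T'$ with probability at most $1/32$. So with probability at least $1/16$, the above event occurs and $x,y\in T'$.

Let $v\in T'$. The choice $z=v$ shows that $W_a(v)\le W(v)$. For every $z\in T$, the bound $\sigma(v)\le K$ and \eqref{eq:dtau} imply $W(z)+Kd_\tau(v,z)\ge W(v)-Kk\tau$. Since also $M\ge W(v)$, we conclude from \eqref{eq:param} that
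\[
0\ \le\ W(v)-W_a(v)\ \le\ Kk\tau\ \le\ \frac{2^a}{4\alpha}\ \le\ \frac{2^j}{4\alpha}.
\]
Applying this to $x$ and $y$ gives $|W_a(x)-W_a(y)|\ge2^j/(4\alpha)\ge d(x,y)/(8\alpha)$.
\end{proof}

\subsection{Combining the bands}

We can now prove the main result. It does not depend on the number of nodes or on the range of the edge lengths.

\begin{theorem}\label{thm:line}
Let $\Gs$ be a connected $K_h$-minor-free graph with nonnegative edge lengths, and let $T$ be a set of $k\ge2$ terminals. There is a random potential $F:\Vs\to\R$ that is always $1$-Lipschitz and satisfies
\[
\Pr\big[\,|F(x)-F(y)|\ge d(x,y)/D_0\,\big]\ \ge\ \frac1{64}\qquad\text{for all } x,y\in T,
\]
where $D_0=O\big(\alpha_h\sqrt{h\log(hk)}\big)$. In particular, $F$ solves Problem~\ref{prob:line} with distortion $D=64D_0$, which is $O(\sqrt{\log k})$ for fixed $h$.
\end{theorem}

\begin{proof}
Consider the multiples $a$ of $L$ for which $(2^a,2^{a+L}]$ contains a distance between two terminals. There are at most $k^2$ of them. By a fair coin, keep either those with even $a/L$ or those with odd $a/L$. Call the resulting set $\mathcal{A}$. For each $a\in\mathcal{A}$, run Algorithm~\ref{alg:band} and draw a further random sign $\eta_a$. On $T$, define
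\[
F=\frac1{K+3}\sum_{a\in\mathcal{A}}\eta_aW_a .
\]

Let $x\ne y$ be terminals and $\rho=d(x,y)$. We bound the terms $|W_a(x)-W_a(y)|$ with Lemma~\ref{lem:band}, using that the elements of $\mathcal{A}$ are at least $2L$ apart.
\begin{itemize}
\item The terms with $\rho\le2^{a-L}$ vanish.
\item The terms with $2^{a+L}\le\rho$ add up to at most $2\rho\,(1+4^{-L}+4^{-2L}+\cdots)\le3\rho$.
\item At most one $a\in\mathcal{A}$ has $2^{a-L}<\rho<2^{a+L}$, and its term is at most $K\rho$.
\end{itemize}
Thus $F$ is $1$-Lipschitz on $T$, and we extend it to $\Vs$.

Next, let $a$ be the multiple of $L$ with $2^a<\rho\le2^{a+L}$. With probability $1/2$, it belongs to $\mathcal{A}$. Given that, $|W_a(x)-W_a(y)|\ge\rho/(8\alpha)$ with probability at least $1/16$. Given all other random choices, at least one value of $\eta_a$ makes $(K+3)|F(x)-F(y)|\ge|W_a(x)-W_a(y)|$. The claim follows with $D_0=8\alpha(K+3)$ and \eqref{eq:param}.
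\end{proof}

The construction samples polynomially many partitions and uses polynomially many arithmetic operations, exponentials and logarithms.

\section{Consequences for flows and cuts}\label{sec:cons}

In this section, $D$ is the distortion from Theorem~\ref{thm:line} for the $k$ endpoints of the demand pairs.

\subsection{Local interactions}

\begin{theorem}\label{thm:gap}
In every polymatroidal network on a connected $K_h$-minor-free graph,
\[
\nu^*\ \le\ \min_S\frac{\fh(\delta(S))}{b(S)}\ \le\ 2D\,\nu^* .
\]
Hence, the flow-cut gap is $O(\sqrt{\log k})$ for fixed $h$.
\end{theorem}

\begin{proof}
For an optimal flow and any partition of $\delta(S)$ as in \eqref{eq:conv}, we have $\nu^*b(S)\le\sum_{e\in\delta(S)}\varphi(e)\le\sum_vf_v(C_v)$. This is the first inequality.

For the second, take the edge lengths from Lemma~\ref{lem:dual} and apply Theorem~\ref{thm:line}. Some outcome $F$ satisfies
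\begin{equation}\label{eq:outcome}
\sum_ib_i|F(s_i)-F(t_i)|\ \ge\ \frac1D\sum_ib_i\,d(s_i,t_i)\ \ge\ \frac1D .
\end{equation}
Lemma~\ref{lem:round} now gives a set of sparsity at most $2D\sum_v\ft_v(y_v)\le2D\nu^*$.
\end{proof}

In a \emph{node-capacitated} network, the total flow on the paths that contain $v$ may not exceed $\mathrm{cap}(v)$. A node set $X$ \emph{separates} a pair if it meets every path between the two nodes, endpoints included.

\begin{corollary}\label{cor:node}
Let $\nu^*_{\mathrm{node}}$ be the maximum concurrent flow in a node-capacitated network on a connected $K_h$-minor-free graph. There is a node set $X$ that separates pairs of total demand $B>0$ and has $\sum_{v\in X}\mathrm{cap}(v)\le2D\,\nu^*_{\mathrm{node}}\,B$.
\end{corollary}

\begin{proof}
Let $f_v(A)=\mathrm{cap}(v)$ for all nonempty $A\subseteq\delta(v)$. Every flow that is feasible in \eqref{eq:flow} respects the node capacities, so $\nu^*\le\nu^*_{\mathrm{node}}$. Take an optimal set $S$ in Theorem~\ref{thm:gap} and an optimal partition of $\delta(S)$ in \eqref{eq:conv}. The set $X=\{v:C_v\ne\emptyset\}$ has capacity $\fh(\delta(S))$. It meets every edge of $\delta(S)$, so $B\ge b(S)$.
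\end{proof}

\subsection{Arbitrary interactions}

For a single function $f$ on all edges, the flow-cut gap can be linear in the number of nodes even on a path \citep{jb}. The loss occurs in the step from a potential to a cut. The step from a flow to a potential loses nothing for one pair, and we can now determine what it loses for many pairs. Let $\nabla F(uv)=|F(u)-F(v)|$, and let
\[
\pi^*=\inf_F\ \frac{\ft(\nabla F)}{\sum_ib_i|F(s_i)-F(t_i)|},
\]
where $F$ ranges over the potentials for which the denominator is positive.

\begin{corollary}\label{cor:coop}
For every capacity function $f$ on the edges of a connected $K_h$-minor-free graph, $\nu^*\le\pi^*\le D\nu^*$. There are planar instances with $\nu^*>0$ and $\pi^*=\Omega(\sqrt{\log k})\,\nu^*$.
\end{corollary}

\begin{proof}
An optimal flow satisfies
\[
\nu^*\sum_ib_i|F(s_i)-F(t_i)|\ \le\ \sum_e\varphi(e)\nabla F(e)\ \le\ \ft(\nabla F),
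\]
where the last step integrates the capacity constraints over the level sets of $\nabla F$. Hence $\nu^*\le\pi^*$.

For the upper bound, apply Lemma~\ref{lem:dual} with the single group $\Es$, and choose $F$ as in \eqref{eq:outcome}. Then $\nabla F\le\ell$, so $\ft(\nabla F)\le\ft(\ell)\le\nu^*$.

For the lower bound, take the diamond graph $\Gs_q$ with $f(A)=\min\{1,|A|\}$, and place demand $d(x,y)$ on each pair $\{x,y\}\in Q$. The capacity constraints say that $\sum_e\varphi(e)\le1$. So shortest paths are optimal, and $\nu^*=2^{-q}/(q+1)$. If $F$ is scaled such that $\ft(\nabla F)=\max_e\nabla F(e)=2^{-q}$, then $F$ is $1$-Lipschitz. Proposition~\ref{prop:lower} gives $\pi^*\ge2^{-q}/\sqrt{q+1}=\sqrt{q+1}\,\nu^*$.
\end{proof}

\section{Discussion}

We have shown that the dominated $\ell_1$ distortion of $k$ points in a planar or minor-free graph is $\Theta(\sqrt{\log k})$ in the worst case. Rao's bound for embeddings into $\ell_2$ can thus be attained with coordinates that are each Lipschitz, and so it carries over to networks in which edges share their capacity.

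The excluded minor is used twice. Padded decompositions provide one function for each scale, and the bound on the VC-dimension limits how these functions can align. Smoothing connects the two. It costs only the additive term $O(\log\beta)$ in Lemma~\ref{lem:slope}, which is of lower order.

\subsection{Open problems}

Proposition~\ref{prop:lower} shows that line embeddings cannot give a flow-cut gap below $\sqrt{\log k}$. It gives no lower bound on the gap itself, since Lemma~\ref{lem:round} only charges for interactions at single nodes. Is the gap of planar polymatroidal networks bounded by a constant? A positive answer would need a more flexible type of embedding, such as the one of \citet{lmm15} for a single face.

A second question concerns the role of Lemma~\ref{lem:vc}. Doubling metrics also have padded decompositions, but their distance functions need not have bounded VC-dimension. Does the bound of Theorem~\ref{thm:line} hold for them? Finally, we have not optimized the dependence on $h$, and we do not know whether the factor $\sqrt h$ can be replaced by a power of $\log h$.

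\end{document}
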